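\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\LL}{{\cal L}}
\newcommand{\cS}{{\cal S}}
\newcommand{\cN}{{\cal N}}
\newcommand{\cE}{{\cal E}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\tle}{\trianglelefteq}

\begin{document}
\title{A Proof of the Cross-Product Conjecture\\ for Linear Extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the cross-product conjecture of Brightwell, Felsner and Trotter on linear extensions of finite posets. In geometric terms, a local Alexandrov--Fenchel type inequality, which fails for general convex bodies, holds with constant one for certain sections of order polytopes.
\end{abstract}

\section{Introduction and Results}

Since the works of Stanley~\cite{St} and of Kahn and Saks~\cite{KS}, mixed volumes have been a principal source of inequalities for linear extensions of partially ordered sets. This note concerns an inequality of the same family which the general theory of mixed volumes gives only up to a factor of two.

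Let $(P,\prec)$ be a poset with $n$ elements. A linear extension of $P$ is an order preserving bijection $L:P\to\{1,\dots,n\}$. Fix distinct $x,y,z\in P$. For $k,\ell\ge1$, let $\cE(k,\ell)$ be the set of linear extensions with
$$L(y)-L(x)=k,\qquad L(z)-L(y)=\ell,$$
and put $F(k,\ell)=|\cE(k,\ell)|$. In their 1995 work on the $\frac13$--$\frac23$ problem, Brightwell, Felsner and Trotter~\cite{BFT} conjectured that
\begin{equation}\label{CPC}
F(k,\ell)\,F(k+1,\ell+1)\le F(k+1,\ell)\,F(k,\ell+1).
\end{equation}
This is known as the cross-product conjecture. Our main result confirms it.

\begin{thm}\label{main}
For every finite poset, all distinct elements $x,y,z$, and all integers $1\le k\le k'$ and $1\le \ell\le\ell'$, one has
$$F(k,\ell)\,F(k',\ell')\le F(k',\ell)\,F(k,\ell').$$
\end{thm}

Equality holds, for instance, when $y$ is comparable with every element. The case $k=\ell=1$ of~\eqref{CPC} was proved in~\cite{BFT} using the Ahlswede--Daykin four functions theorem. Chan, Pak and Panova proved~\eqref{CPC} for posets of width two~\cite{CPP1}. For arbitrary posets, the best earlier estimate known to us is also theirs~\cite{CPP2}: the right-hand side of~\eqref{CPC} is at least $\frac12+\varepsilon$ times the left-hand side, where $\varepsilon>0$ depends on the poset. They also showed that the extension of the conjecture to indices of arbitrary sign is false.

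To see the geometry, assume $x\prec y\prec z$. Let $A$, $K$ and $T$ be the sections of the order polytope of $P$ on which $(t_y-t_x,\,t_z-t_y)$ equals $(0,0)$, $(1,0)$ and $(0,1)$ respectively. Up to normalization, $F(k,\ell)$ is the mixed volume $V(K[k-1],T[\ell-1],A[n-k-\ell])$, see~\cite{CPP2}. Thus~\eqref{CPC} reads
\begin{equation}\label{MV}
V(K,A,{\cal C})\,V(T,A,{\cal C})\ge V(K,T,{\cal C})\,V(A,A,{\cal C}),
\end{equation}
where ${\cal C}=(K[k-1],T[\ell-1],A[n-k-\ell-2])$. Artstein-Avidan, Florentin and Ostrover~\cite{AFO} studied this inequality when ${\cal C}$ consists of copies of $A$. They showed that, with a dimensional factor, it holds for mixed discriminants, although it fails for general convex bodies. It is now known to fail even for zonoids~\cite{Sk}. Without that factor, it holds for all $K$ and $T$ only if $A$ is a simplex~\cite{LW}. A proof of~\eqref{MV} must therefore use the order structure.

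Our point of view resembles that of~\cite{AFO}. There the inequality is read as the monotonicity of a quotient of mixed volumes, and for discriminants this quotient is expanded as a sum over directions. Here the quotient is $F(k,\ell+1)/F(k,\ell)$. We write it as the average of a sum over directions in a lattice of ideals, and compare these sums for $k$ and $k+1$ term by term. The directions are selected by the dual solution of a transportation problem.

The comparison rests on a second monotonicity statement. Suppose some elements of $P$ are {\it marked}. For an up-closed set $Q\subset P$ and an integer function $d$ on the marked elements, let $g(Q,d)$ be the number of linear extensions $L$ of $Q$ with $L(m)=d(m)$ for every marked $m\in Q$. In particular $g(\emptyset,d)=1$. Write $(Q,d)\sqsubseteq(Q',d')$ if
$$Q'\subset Q\quad\text{and}\quad d'(m)+|Q\setminus Q'|\le d(m)\ \text{ for all marked } m\in Q'.$$
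This relation is transitive.

\begin{thm}\label{mono}
Let $(Q,d)\sqsubseteq(Q',d')$, and let $u\in Q'$ be an unmarked minimal element of $Q$. Then
$$g(Q-u,d)\,g(Q',d')\le g(Q,d)\,g(Q'-u,d').$$
\end{thm}

With no marked elements this is a form of Fishburn's inequality~\cite{Fi}.

Section~\ref{sec-pos} contains the proof of Theorem~\ref{mono}. In Section~\ref{sec-lat} we prove a correlation inequality on lattices of ideals. In Section~\ref{sec-loose} we apply it twice, and obtain~\eqref{CPC} under a non-degeneracy assumption. This assumption is removed in Section~\ref{sec-gen}.

\medskip
\noindent{\bf Notations:} We write $I+v$ for $I\cup\{v\}$ and $I-v$ for $I\setminus\{v\}$. Inclusions need not be strict. The number of linear extensions of a subposet $Q$ is $e(Q)$. An ideal is a down-closed subset of $P$. For $c\in P$, let $\LL_c$ be the family of ideals $I$ with
$$\{v:v\prec c\}\subset I\subset\{v:v\not\succeq c\}.$$
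These are the possible sets of elements preceding $c$ in a linear extension, and they are closed under union and intersection. For $K,J\in\LL_c$ we write $K\to J$, and call this an edge, if $J$ is obtained from $K$ by adding one element. We write $K\tle J$ if $K\to J$ or $K=J$.

\section{Linear Extensions with Prescribed Positions}\label{sec-pos}

Both results of this section come from sorting linear extensions by their first element.

\begin{proof}[{\bf Proof of Theorem~\ref{mono}}]
We use induction on $|Q|+|Q'|$. If $Q'=\{u\}$, then $u$ is maximal, and the claim is $g(Q-u,d)\le g(Q,d)$. This follows by placing $u$ last. Assume from now on that $|Q'|\ge2$.

Let $V$ be the set of minimal elements $v$ of $Q-u$ which are unmarked or satisfy $d(v)=1$. Put $h=g(Q-u,d-1)$, and for $v\in V$ put
$$q_v=g(Q-u-v,d-1),\qquad
p_v=\begin{cases} g(Q-v,d-1),& v\not\succ u,\\ 0,& v\succ u.\end{cases}$$
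Then
$$G:=g(Q,d)=h+\sum_{v\in V}p_v,\qquad G_u:=g(Q-u,d)=\sum_{v\in V}q_v.$$
Define $V',h',p'_v,q'_v,G',G'_u$ in the same way from $(Q',d')$. We must show $G_uG'\le GG'_u$.

If $v\in V'$ and $v\not\succ u$, then $(Q,d)\sqsubseteq(Q',d')\sqsubseteq(Q'-v,d'-1)$. Hence, by induction,
\begin{equation}\label{ind1}
G_u\,p'_v\le G\,q'_v,\qquad G'_u\,p'_v\le G'q'_v\qquad (v\in V'),
\end{equation}
the case $v\succ u$ being trivial. If $h'=0$, we sum the first of these inequalities and are done.

Suppose $h'>0$. Then $d(m)\ge d'(m)\ge2$ for every marked $m\in Q'$. Thus the elements of $V\cap Q'$ are unmarked, and they belong to $V'$. Set
$$\Delta_v=G'q_v-G'_up_v,\qquad \Delta'_v=G'q'_v-G'_up'_v .$$
By~\eqref{ind1} we have $\Delta'_v\ge0$. Moreover,
\begin{equation}\label{sums}
\sum_{v\in V'}\Delta'_v=h'G'_u,\qquad \sum_{v\in V}\Delta_v=hG'_u+G_uG'-GG'_u .
\end{equation}

If $v\in V\setminus Q'$, then $v\not\succ u$, since $Q'$ is up-closed. Also $(Q-v,d-1)\sqsubseteq(Q',d')$, so $\Delta_v\le0$ by induction.

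If $v\in V\cap Q'$, induction gives
$$q_v\,p'_v\le p_v\,q'_v,\qquad q_v\,h'\le h\,q'_v .$$
The first inequality is trivial for $v\succ u$. Otherwise it comes from the element $u$ and the relation $(Q-v,d-1)\sqsubseteq(Q'-v,d'-1)$. The second comes from the element $v$ and the relation $(Q-u,d-1)\sqsubseteq(Q'-u,d'-1)$. When $q_v>0$ it follows that $q'_v>0$ and
$$\Delta_v\le\frac{q_v}{q'_v}\,\Delta'_v\le\frac{h}{h'}\,\Delta'_v .$$
When $q_v=0$ we have $\Delta_v\le0$.

Altogether $\sum_V\Delta_v\le\frac h{h'}\sum_{V'}\Delta'_v$. By~\eqref{sums}, this is the required inequality.
\end{proof}

When $g(Q,d)>0$, a {\it random extension of $(Q,d)$} is one chosen uniformly among those counted by $g(Q,d)$. The next lemma follows a single discrepancy between two of them, as in the basic coupling of particle systems.

\begin{lem}\label{couple}
Let $g(Q,d)>0$, let $0\le j<|Q|$, and let $S$ be the set of the first $j$ elements of a random extension of $(Q,d)$.
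\begin{itemize}
\item[(i)] Let $v$ be an unmarked minimal element of $Q$ with $g(Q-v,d)>0$. There is a coupling in which $S-v$ lies among the first $j$ elements of a random extension of $(Q-v,d)$.
\item[(ii)] Let $g(Q,d+1)>0$. There is a coupling in which $S$ lies among the first $j+1$ elements of a random extension of $(Q,d+1)$.
\end{itemize}
\end{lem}

\begin{proof}[{\bf Proof of Lemma~\ref{couple}}]
We prove $(i)$ by induction on $j$, the case $j=0$ being trivial. Call the two random extensions $L$ and $L^*$. If $L$ can start with $w\ne v$, then Theorem~\ref{mono}, applied to $v$ and $(Q,d)\sqsubseteq(Q-w,d-1)$, gives
$$\frac{g(Q-w,d-1)}{g(Q,d)}\le\frac{g(Q-v-w,d-1)}{g(Q-v,d)} .$$
These are the probabilities that $L$ and $L^*$ start with $w$. So we may arrange that whenever $L$ starts with some $w\ne v$, so does $L^*$. In that case we apply the induction hypothesis to $(Q-w,d-1)$ and $v$. If $L$ starts with $v$, then no marked element has position $1$, and $L^*$ starts with an unmarked element $v^*$. We then apply the induction hypothesis to $(Q-v,d-1)$ and $v^*$.

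For $(ii)$, note that $d\ge1$ on the marked elements of $Q$. Hence a random extension of $(Q,d+1)$ starts with an unmarked element $v$ and continues as a random extension of $(Q-v,d)$. Now use $(i)$.
\end{proof}

\begin{rem}{\rm
Mark a single element, and let $N_k=g(P,k)$. For $k\ge2$, sum the inequality of Theorem~\ref{mono} for $(P,k)\sqsubseteq(P,k-1)$ over all unmarked minimal $u$. The result is $N_{k+1}N_{k-1}\le N_k^2$, which Stanley~\cite{St} derived from the Alexandrov--Fenchel inequality.}
\end{rem}

\section{A Correlation Inequality for Ideals}\label{sec-lat}

Fix a lattice $\LL=\LL_c$ and functions $a,a':\LL\to(0,\infty)$ and $b,b':\LL\to[0,\infty)$. Let $\cS=\{b>0\}$ and $s(X)=\sum_{X\to Z}b(Z)$. For $w\in K$, put $\alpha(K,w)=a(K-w)/a(K)$ if $K-w\in\LL$, and $\alpha(K,w)=0$ otherwise. We consider the following conditions, in which all ideals belong to $\LL$.

\begin{itemize}
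\item[(A1)] If $K\tle J$, $w\in K$ and $J-w\in\LL$, then
$$a'(J-w)\,a(K)\le a'(J)\,a(K-w).$$
\item[(A2)] For every edge $K\to I=K+v$,
$$\sum_{w\in K}\big(\alpha(K,w)-\alpha(I,w)\big)_+\le\alpha(I,v).$$
\item[(B1)] If $X\to Y$, $X\tle Z$ and $Z\ne Y$, then $b(Z)\,b'(Y)\le b'(X)\,b(Y\cup Z)$.
\item[(B2)] One has $s\le b'$, and $s(Y)\,b'(X)\le s(X)\,b'(Y)$ for every edge $X\to Y$.
\item[(B3)] The family $\cS$ is non-empty and up-closed in $\LL$. If $b'(Y)>0$, $Y\notin\cS$ and $I\in\cS$, then $Y+w\in\cS$ for some $w\in I\setminus Y$.
\end{itemize}

Let $\mu$ and $\mu'$ be the probability measures proportional to $ab$ and $a'b$. A coupling of $I\sim\mu$ and $J\sim\mu'$ is {\it admissible} if $|J\setminus I|\le1$ almost surely. Its {\it cost} is $\EE|I\setminus J|$.

\begin{prop}\label{corr}
Assume the five conditions above. Assume also that there is an admissible coupling, of minimal cost among admissible couplings, in which $I\cap J\in\cS$ almost surely. Then
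$$\Big(\sum_\LL ab\Big)\Big(\sum_\LL a'b'\Big)\le\Big(\sum_\LL a'b\Big)\Big(\sum_\LL ab'\Big).$$
\end{prop}

If $b>0$ everywhere, then (B3) is automatic, and the last assumption only asks that some admissible coupling exist.

We first introduce the sums over directions mentioned in the introduction. A {\it potential} is a function $\phi:\LL\to{\mathbb Z}$ with $\phi(Y)\le\phi(X)+1$ on every edge $X\to Y$. Edges with equality are called {\it steep}. Let $\cN_\phi(X)$ be the set of endpoints of the steep edges leaving $X$. If there are none, let $\cN_\phi(X)=\{X\}$. Put
$$\tau_\phi(X)=\frac{b'(X)}{\sum_{Z\in\cN_\phi(X)}b(Z)}$$
whenever the denominator is positive. For $K\in\cS$ define
$$f_{a,\phi}(K)=\sum_{X:\,K\in\cN_\phi(X)}\frac{a(X)}{a(K)}\,\tau_\phi(X).$$
Every term here is defined, since $b(K)>0$. Changing the order of summation gives
\begin{equation}\label{mass}
\sum_{\cS}ab\,f_{a,\phi}\le\sum_\LL ab',
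\end{equation}
with equality if $\tau_\phi$ is defined wherever $b'>0$. The same holds with $a'$ in place of $a$.

\begin{lem}\label{steep}
If $K\in\cS$ and the edge $K\to I$ is steep, then $f_{a,\phi}(K)\le f_{a,\phi}(I)$.
\end{lem}

\begin{proof}[{\bf Proof of Lemma~\ref{steep}}]
Write $\tau=\tau_\phi$. Suppose that $X\to Y$ is steep, that some steep edge leaves $Y$, and that $\tau(X)$ and $\tau(Y)$ are defined. We claim that
\begin{equation}\label{tau}
\tau(X)\le\tau(Y).
\end{equation}
By (B2), both $b'(X)$ and $b'(Y)$ are positive. Let $Z$ range over the endpoints of the non-steep edges leaving $X$. The edge $Y\to Y\cup Z$ is not steep either, since $\phi(Y\cup Z)\le\phi(Z)+1\le\phi(Y)$. Hence (B1) and (B2) give
$$\frac1{\tau(Y)}\le\frac{s(Y)-\sum_Z b(Y\cup Z)}{b'(Y)}\le\frac{s(X)-\sum_Z b(Z)}{b'(X)}=\frac1{\tau(X)},$$
which proves~\eqref{tau}.

Let $I=K+v$, and let $W$ be the set of $w$ for which $K-w\to K$ is a steep edge. Since $K\notin\cN_\phi(K)$,
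$$f_{a,\phi}(K)=\sum_{w\in W}\alpha(K,w)\,\tau(K-w).$$
For $w\in W$, inequality~\eqref{tau} gives $\tau(K-w)\le\tau(K)$. Let $W_0=\{w\in W: I-w\in\LL\}$. For $w\in W_0$ both edges $K-w\to I-w\to I$ are steep, because $\phi(I)=\phi(K-w)+2$. So for these $w$ we also have $\tau(K-w)\le\tau(I-w)$. Therefore
$$f_{a,\phi}(K)\le\sum_{w\in W_0}\alpha(I,w)\,\tau(I-w)+\tau(K)\sum_{w\in W}\big(\alpha(K,w)-\alpha(I,w)\big)_+ .$$
By (A2), the last term is at most $\alpha(I,v)\tau(K)$. The resulting bound is a sum of distinct terms of $f_{a,\phi}(I)$.
\end{proof}

Given a potential $\phi$, define
\begin{equation}\label{psi}
\psi(J)=\max_{K\tle J}\phi(K).
\end{equation}
This is again a potential. Indeed, if $Y\to J$ and $K\tle J$, then $K\cap Y\tle K$ and $K\cap Y\tle Y$, so $\phi(K)\le\psi(Y)+1$.

\begin{lem}\label{down}
If $K\in\cS$, $K\tle J$ and $\phi(K)=\psi(J)$, then $f_{a',\psi}(J)\le f_{a,\phi}(K)$.
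\end{lem}

\begin{proof}[{\bf Proof of Lemma~\ref{down}}]
We use the following observation.
\begin{itemize}
\item[$(*)$] If $X\tle Y$, $\phi(X)=\psi(Y)$, and $X\to X+v$ is steep for $\phi$, then $v\notin Y$ and $Y\to Y+v$ is steep for $\psi$.
\end{itemize}
Indeed, $\phi(X+v)>\psi(Y)\ge\phi(Y)$, so $X+v\ne Y$ and hence $v\notin Y$. Then $X+v\tle Y+v$, which gives $\psi(Y+v)\ge\psi(Y)+1$.

Consider a term of $f_{a',\psi}(J)$, indexed by an ideal $Y$ with $J\in\cN_\psi(Y)$. We show that it is at most the term of $f_{a,\phi}(K)$ indexed by $X=K\cap Y$.

Suppose $Y=J$. No $\psi$-steep edge leaves $J$, so $\cN_\phi(K)=\{K\}$ by $(*)$. The two terms are $b'(J)/b(J)$ and $b'(K)/b(K)$. They coincide if $K=J$. Otherwise the first is at most the second by (B1) with $Z=X=K$.

Suppose $Y=J-w$ with $w\in J$, so that $\psi(Y)=\phi(K)-1$. Then $K\ne Y$, hence $w\in K$ and $X=K-w\tle Y$. From
$$\phi(X)\le\psi(Y)=\phi(K)-1\le\phi(X)$$
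we see that $X\to K$ is steep for $\phi$, and that $\phi(X)=\psi(Y)$. By $(*)$, the map $Z\mapsto Y\cup Z$ injects $\cN_\phi(X)$ into $\cN_\psi(Y)$. Using (B1) when $X\ne Y$, we obtain $\tau_\psi(Y)\le\tau_\phi(X)$. Finally, $a'(Y)/a'(J)\le a(X)/a(K)$ by (A1).

Distinct ideals $Y$ give distinct ideals $X$, and the lemma follows.
\end{proof}

It remains to choose the potential.

\begin{proof}[{\bf Proof of Proposition~\ref{corr}}]
Fix a coupling as in the statement. By linear programming duality, there are $\Phi,\Psi:\cS\to{\mathbb R}$ such that
$$\Phi(I)-\Psi(J)\le|I\setminus J|\quad\text{ whenever }\ |J\setminus I|\le1,$$
with equality on the support of the coupling. Passing to integer parts preserves both properties, so we take $\Phi$ and $\Psi$ integer valued. For $K\in\LL$ put
$$\phi(K)=\max\big\{\Phi(I)-|I\setminus K|\ :\ I\in\cS,\ I\supset K\big\}.$$
The largest ideal of $\LL$ lies in $\cS$, so $\phi$ is finite, and it is clearly a potential. Define $\psi$ by~\eqref{psi}. If $K\tle J$ and $I\supset K$, then $|J\setminus I|\le1$ and $|I\setminus J|\le|I\setminus K|$. Hence $\psi\le\Psi$ on $\cS$.

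Let $(I,J)$ be in the support of the coupling, and let $K=I\cap J$. Then $K\in\cS$, $K\tle J$, and
$$\Psi(J)=\Phi(I)-|I\setminus K|\le\phi(I)-|I\setminus K|\le\phi(K)\le\psi(J)\le\Psi(J).$$
Equality holds throughout. Thus $\phi(K)=\psi(J)$, and $I$ is reached from $K$ along steep edges. Lemmas~\ref{down} and~\ref{steep} yield
\begin{equation}\label{point}
f_{a',\psi}(J)\le f_{a,\phi}(K)\le f_{a,\phi}(I).
\end{equation}

Next we check that $\tau_\psi(Y)$ is defined whenever $b'(Y)>0$. This is clear for $Y\in\cS$, as $\cS$ is up-closed. For $Y\notin\cS$, write $\psi(Y)=\Phi(I)-|I\setminus X|$, where $X\tle Y$ and $X\subset I\in\cS$. Take $w\in I\setminus Y$ as in (B3). The ideal $X'=(Y+w)\cap I$ contains $X+w$ and satisfies $X'\tle Y+w$. Hence $\psi(Y+w)\ge\phi(X')\ge\psi(Y)+1$, and so $Y+w\in\cN_\psi(Y)\cap\cS$.

Consequently~\eqref{mass} is an equality for $a'$ and $\psi$. Taking expectations in~\eqref{point}, we get
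$$\frac{\sum a'b'}{\sum a'b}=\EE f_{a',\psi}(J)\le\EE f_{a,\phi}(I)\le\frac{\sum ab'}{\sum ab},$$
as required.
\end{proof}

\section{Cutting a Linear Extension}\label{sec-loose}

We apply Proposition~\ref{corr} to functions which count the two parts of a linear extension cut at an element $c$.

\begin{lem}\label{verify}
Let $c\in P$ and $\LL=\LL_c$.
\begin{itemize}
\item[(i)] Mark a non-empty set of elements above $c$, and let $d\ge1$. Then {\rm (B1)} and {\rm (B2)} hold for
$$b(X)=g(P\setminus(X+c),d),\qquad b'(X)=g(P\setminus(X+c),d+1).$$
\item[(ii)] Mark a possibly empty set of elements below $c$, and let $d\ge1$. Let $a(I)$ and $a'(I)$ count the linear extensions of an ideal $I$ in which the marked elements have positions $d$ and $d+1$ respectively, counted from the end. If $a,a'>0$ on $\LL$, then {\rm (A1)} and {\rm (A2)} hold.
\end{itemize}
\end{lem}

\begin{proof}[{\bf Proof of Lemma~\ref{verify}}]
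$(i)$ Let $X\to Y=X+v$ and $Q=P\setminus(X+c)$. Let $Q'$ be either $Q$ or $Q-w$, where $w\ne v$ is an unmarked minimal element of $Q$. Since $(Q,d+1)\sqsubseteq(Q',d)$, Theorem~\ref{mono} gives
\begin{equation}\label{bF}
g(Q',d)\,b'(Y)\le b'(X)\,g(Q'-v,d).
\end{equation}
This contains (B1). Sorting by the first element, we have $b'(X)=s(X)+t(X)$, where $t(X)$ is the sum of $g(Q-w,d)$ over the unmarked minimal elements $w\succ c$ of $Q$. These elements remain minimal in $Q-v$. Summing~\eqref{bF} over them gives $t(X)b'(Y)\le b'(X)t(Y)$, and (B2) follows.

$(ii)$ We use Theorem~\ref{mono} for the reversed order. Condition (A1) is the case $(J,d+1)\sqsubseteq(K,d)$, with the element $w$. For (A2), let $K\to I=K+v$, where we may assume $K\ne\emptyset$. The reversed form of~\eqref{bF} says that
\begin{equation}\label{aF}
\frac{a'(K)}{a(K)}\le\frac{a'(I)}{a(I)},\qquad \frac{a(I-w)}{a'(I)}\le\frac{a(K-w)}{a'(K)}
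\end{equation}
for every unmarked maximal element $w\ne v$ of $I$. The numbers $\pi_I(w)=a(I-w)/a'(I)$ form a probability distribution on the unmarked maximal elements of $I$, and similarly for $\pi_K$. By~\eqref{aF}, $\pi_I\le\pi_K$ except at $v$. Passing to complements, we get $\pi_K(W)\le\pi_I(W+v)$ for every $W\subset K$. Choose $W=\{w:\alpha(K,w)>\alpha(I,w)\}$, and multiply by the first inequality in~\eqref{aF}. This gives
$$\sum_{w\in W}\alpha(K,w)\le\alpha(I,v)+\sum_{w\in W}\alpha(I,w),$$
which is (A2).
\end{proof}

Call a triple $x\prec y\prec z$ {\it $r$-loose} if the following two conditions hold.
\begin{itemize}
\item[(L1)] Every $v\succ x$ satisfies $v\succeq y$, and at least $r$ elements below $y$ are incomparable with $x$.
\item[(L2)] Every $v\prec z$ satisfies $v\preceq y$, and at least $r$ elements above $y$ are incomparable with $z$.
\end{itemize}

\begin{prop}\label{loose}
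If $(x,y,z)$ is $r$-loose and $1\le k,\ell\le r$, then the four numbers in~\eqref{CPC} are positive, and~\eqref{CPC} holds.
\end{prop}

We keep these assumptions for the rest of the section. For $I\in\LL_y$, let $a_j(I)$ count the linear extensions of $I$ with $x$ in position $j$ from the end. Let $b_j(I)$ count the linear extensions of $P\setminus(I+y)$ with $z$ in position $j$. Then
\begin{equation}\label{Fsum}
F(i,j)=\sum_{I\in\LL_y}a_i(I)\,b_j(I).
\end{equation}
By (L2), $z$ is minimal in $P\setminus(I+y)$, and at least $r$ other elements of this set are not above $z$. Hence $b_j>0$ on $\LL_y$ for $1\le j\le r+1$. In the same way, (L1) gives $a_j>0$ for these $j$.

We also cut at $x$. Mark $y$ and $z$, and for $X\in\LL_x$ put
$$g_j(X)=g\big(P\setminus(X+x),\,(j,j+\ell)\big).$$
For a uniform element of $\cE(j,\ell)$, the set preceding $x$ has law proportional to $e(X)g_j(X)$. Since $b_\ell>0$, we have $g_j(X)>0$ exactly when some $I\in\LL_y$ contains $X$ and has $|I\setminus X|=j$. Writing $D$ and $E$ for the smallest and largest ideals of $\LL_y$, this means
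\begin{equation}\label{supp}
g_j(X)>0\iff|D\setminus X|\le j\le|E\setminus X| .
\end{equation}
Note that~\eqref{supp} uses only (L2).

\begin{lem}\label{atx}
Let $X$ and $X'$ be the sets preceding $x$ in uniform elements of $\cE(k,\ell)$ and $\cE(k+1,\ell)$ respectively. They can be coupled so that $X'\subset X$.
\end{lem}

\begin{proof}[{\bf Proof of Lemma~\ref{atx}}]
By Strassen's theorem~\cite{Str}, such a coupling exists if and only if $\EE\chi(X')\le\EE\chi(X)$ for every increasing $\chi:\LL_x\to{\mathbb R}$.

We first dispose of the upper bound in~\eqref{supp}. Add to $P$ a chain of $M$ elements above all of $P$, and a chain $H$ of $k+1$ elements above $x$, with no other relations beyond those forced by transitivity. This preserves (L2) and $\LL_x$. For $j=k,k+1$, the number of elements of the new $\cE(j,\ell)$ with a given set $X$ before $x$ is
$$\binom{M+k+1}{k+1}e(X)g_j(X)+O(M^k).$$
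The main term counts those in which $H$ comes after $P$. So the new laws of $X$ and $X'$ converge to the old ones as $M\to\infty$, and it suffices to treat the enlarged poset. There $E\setminus X\supset H$, and for $j=k,k+1$ condition~\eqref{supp} becomes $|D\setminus X|\le j$.

We may assume $\EE\chi(X)=0$. For small $\varepsilon>0$, consider on $\LL_x$ the functions
$$a=e,\qquad a'=(1+\varepsilon\chi)\,e,\qquad b=g_k,\qquad b'=g_{k+1}.$$
Lemma~\ref{verify}$(ii)$, with no marked elements, gives (A2). It also gives (A1) for the pair $(e,e)$, which implies (A1) for $(a,a')$ since $\chi$ is increasing. Lemma~\ref{verify}$(i)$ gives (B1) and (B2).

For (B3), the family $\cS=\{X:|D\setminus X|\le k\}$ is up-closed, and it is non-empty since $F(k,\ell)>0$. If $b'(Y)>0$, $Y\notin\cS$ and $I\in\cS$, then $|D\setminus Y|=k+1>|D\setminus I|$. Hence $(D\cap I)\setminus Y$ is non-empty, and any minimal element $w$ of it satisfies $Y+w\in\cS$.

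It remains to find the coupling of $\mu$ and $\mu'=(1+\varepsilon\chi)\mu$. Consider non-negative flows along the edges inside $\cS$, in either direction, with net outflow $\chi\mu$. Such flows exist because $\cS$ is connected. Choose one for which the total flow $\omega$ in the upward direction is minimal. Any coupling of $J\sim\mu'$ and $I\sim\mu$ produces a flow with net outflow $\varepsilon\chi\mu$: route the mass from $J$ up to $I\cup J$, and then down to $I$. The upward part of this flow is $\EE|I\setminus J|$, so every coupling has cost at least $\varepsilon\omega$. On the other hand, for small $\varepsilon$ we may move $\varepsilon$ times the chosen flow across each edge and leave the remaining mass in place. This is a coupling of cost $\varepsilon\omega$ in which $I$ and $J$ are equal or adjacent. It is admissible, it has minimal cost, and $I\cap J\in\{I,J\}\subset\cS$.

Proposition~\ref{corr} now applies. Since $\sum a'b=\sum ab$, it gives $\sum\chi\, e\,g_{k+1}\le0$, that is, $\EE\chi(X')\le0$.
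\end{proof}

\begin{lem}\label{aty}
Let $I$ and $J$ be the sets preceding $y$ in uniform elements of $\cE(k,\ell)$ and $\cE(k+1,\ell)$ respectively. They can be coupled so that $|J\setminus I|\le1$.
\end{lem}

\begin{proof}[{\bf Proof of Lemma~\ref{aty}}]
Couple $X'\subset X$ by Lemma~\ref{atx}, and condition on this pair. Then $g_k(X)>0$ and $g_{k+1}(X')>0$.

If $g_k(X')=0$, then $|D\setminus X'|=k+1$ by~\eqref{supp}. This forces $J=X'\cup D$, and so $J\subset X\cup D\subset I$.

Otherwise, let $K$ be the set preceding $y$ in a uniform element of $\cE(k,\ell)$ conditioned to have $X'$ before $x$. By Lemma~\ref{couple}$(ii)$ we can couple $K$ and $J$ so that $K\subset J$, and then $|J\setminus K|=1$. Next, join $X'$ to $X$ by a path of edges in $\LL_x$. By~\eqref{supp}, $g_k$ is positive along this path. Applying Lemma~\ref{couple}$(i)$ with $j=k-1$ at each edge, we couple $K$ and $I$ so that $K\subset I$. Gluing the two couplings along $K$ proves the lemma.
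\end{proof}

\begin{proof}[{\bf Proof of Proposition~\ref{loose}}]
On $\LL_y$ take $a=a_k$, $a'=a_{k+1}$, $b=b_\ell$ and $b'=b_{\ell+1}$. These functions are positive. They satisfy (A1), (A2), (B1) and (B2) by Lemma~\ref{verify}, and Lemma~\ref{aty} provides an admissible coupling. By~\eqref{Fsum}, the conclusion of Proposition~\ref{corr} is exactly~\eqref{CPC}.
\end{proof}

\section{General Posets}\label{sec-gen}

To finish, we approximate an arbitrary triple by loose ones.

\begin{proof}[{\bf Proof of Theorem~\ref{main}}]
If no linear extension has $x,y,z$ in this order, there is nothing to prove. Otherwise we may add the relations $x\prec y\prec z$ without changing $F$. Fix $r\ge\max(k',\ell')$.

Form $P_0$ by adding two elements $x_0,z_0$ with $x\prec x_0\prec y\prec z_0\prec z$. Then form $P_M$ by adding six disjoint chains:
\begin{itemize}
\item one of $M$ elements above all of $P_0$, and one of $M$ elements below all of $P_0$;
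\item one of $M^2$ elements above $z$, and one of $M^2$ elements below $x$;
\item one of $r$ elements above $y$, and one of $r$ elements below $y$.
\end{itemize}
Only the relations forced by transitivity are added to these. The triple $(x_0,y,z_0)$ is $r$-loose in $P_M$. Let $F_M$ be its counting function. Multiplying the inequalities of Proposition~\ref{loose} over the unit squares of a rectangle, and cancelling positive factors, we get
\begin{equation}\label{FM}
F_M(k,\ell)\,F_M(k',\ell')\le F_M(k',\ell)\,F_M(k,\ell').
\end{equation}

We now estimate $F_M(p,q)$ for $1\le p,q\le r$ as $M\to\infty$. Fix the induced linear extension $\sigma$ of $P_0$. Let $m$ be the number of elements after $z$ in $\sigma$, and $m'$ the number before $x$. The three upper chains are inserted after $y$, and the three lower chains before $y$, independently of each other.

The two long upper chains can be inserted in
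$$\binom{M^2+M+m}{M+m}=(1+o(1))\binom{M^2+M}{M}M^m$$
ways, and they always come after $z_0$. Exactly $i=q-\sigma(z_0)+\sigma(y)$ elements of the short upper chain must precede $z_0$, so we need $i\ge0$. This chain can then be inserted in $O(M^{2r-2i})$ ways, and in $(1+o(1))M^{2r}/r!$ ways if $i=0$. The same counts hold below $y$, with $m'$ and $i'=p-\sigma(y)+\sigma(x_0)$.

Apart from a factor common to all $\sigma,p,q$, the contribution of $\sigma$ is therefore $O(M^{m+m'-2i-2i'})$. It equals $(1+o(1))M^{m+m'}$ when $i=i'=0$. Furthermore,
$$m+m'=n+1-\big(\sigma(z)-\sigma(x)\big)\le n-1-p-q+i+i',$$
with equality exactly when $x_0$ immediately follows $x$ and $z_0$ immediately precedes $z$. So the exponent of $M$ is at most $n-1-p-q$, and it attains this value exactly when both adjacencies hold and $i=i'=0$. Deleting $x_0$ and $z_0$ maps these $\sigma$ bijectively onto $\cE(p,q)$. We conclude that
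$$F_M(p,q)=\gamma_M\,M^{-p-q}\big(F(p,q)+o(1)\big),$$
where $\gamma_M>0$ does not depend on $p$ and $q$. The factors $\gamma_M$ and the powers of $M$ cancel in~\eqref{FM}. Letting $M\to\infty$ proves the theorem.
\end{proof}

\end{document}
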